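\documentclass[twoside,letterpaper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Eff}{\mathrm{Eff}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\rat}{\mathrm{rat}}
\newcommand{\inte}{\mathrm{int}}

\title[Integral and rational Floer theories]{Integral and rational Floer theories\\ have different spectral invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a closed toric symplectic manifold on which the integral Hamiltonian Floer complex of Bai and Xu, taken with coefficients in $\Q$, is not filtered chain homotopy equivalent to the rational Floer complex given by the classical virtual techniques. The two theories have different barcodes, spectral norms and heavy sets.
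\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and motivation}

Hamiltonian Floer theory \cite{F} has been extended to all closed symplectic manifolds in two ways. The first counts curves with rational weights. It is due to Fukaya--Ono \cite{FO1} and Liu--Tian \cite{LiuT}; see also Pardon \cite{Pa}. The isomorphism of Piunikhin--Salamon--Schwarz \cite{PSS} was constructed in this setting by Lu \cite{Lu}, and the spectral invariants of Schwarz \cite{Sch} by Oh \cite{Oh}; see \cite{FOOO2} for a full account. We call this the \emph{rational theory}.

The second way counts only curves without automorphisms, after a single-valued perturbation of Fukaya--Ono--Parker (FOP) type \cite{FO2,Par,BX1}. It led to the Arnold conjecture over the integers \cite{BX2,Re}. Bai and Xu \cite{BX3} have now developed it into a complete package over $\Z$, with products, spectral invariants and barcodes, and it has been applied to Hamiltonian dynamics in \cite{BSWX}. We call it the \emph{integral theory}.

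The integral theory can be taken with coefficients in $\Q$. One then has two Floer complexes with the same generators and the same action filtration, built from the same moduli spaces. Bai and Xu compare their complex with the classical one on weakly monotone manifolds. For a general manifold they observe that no relation between the two is apparent at the chain level \cite[end of \S1.1]{BX3}. Complexes over a field with isomorphic homology are always homotopy equivalent, so the real problem concerns the filtration. \emph{Are the two complexes filtered homotopy equivalent? Are the spectral invariants and the barcode of a Hamiltonian over $\Q$ independent of the virtual technique?} The purpose of this paper is to answer both questions in the negative.

The closest earlier result is \cite{FP}. It shows that the FOP Poincar\'e pairing can differ from the intersection pairing, so that the integral PSS and SSP maps are not inverse to each other. That is a statement about the identification of Floer homology with $H_*(M)$. It leaves room for a filtered isomorphism of Floer complexes that does not intertwine the PSS maps. The invariants that we compare do not depend on any such identification.

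\subsection{Outline and the main result}

Let $(M,\omega)$ be closed, with $[\omega]$ integral, and put $\Lambda=\Q((T))$. The action of a capped orbit is $\int_0^1H(t,x(t))\,dt-\int v^*\omega$, and multiplication by $T$ lowers it by $1$. (The sign of $H$ is opposite in \cite{BX3}.) For nondegenerate $H$ the two theories give $\Z/2$-graded filtered complexes over $\Lambda$,
\[
CF^{\rat}(H)\qquad\text{and}\qquad CF^{\inte}(H).
\]
In either theory let $c(a,H)$ be the spectral invariant of a Floer homology class $a$, and let $\mathbf 1$ be the unit of the pair-of-pants product. For autonomous $H$ put
\[
\gamma(H)=c(\mathbf 1,H)+c(\mathbf 1,-H),\qquad
\zeta(H)=\lim_{k\to\infty}c(\mathbf 1,kH)/k .
\]
Thus $\gamma(H)$ is the spectral norm of the path generated by $H$. Following \cite{EP}, a compact set $X\subset M$ is \emph{heavy} if $\zeta(H)\ge\min_XH$ for all $H$. Our main result is the following.

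\begin{thm}\label{main}
There are a closed toric K\"ahler manifold $(M,\omega)$ of real dimension $54$ with $[\omega]$ integral, a Hamiltonian circle action on it with moment map $K$, a value $s$ of $K$, and a smooth function $h:\R\to[0,1]$ with the following properties.
\begin{enumerate}
\item[(i)] As $k\to\infty$,
\[
\gamma^{\inte}(k\,h\circ K)=k+O(1),\qquad \gamma^{\rat}(k\,h\circ K)=O(1).
\]
\item[(ii)] The level $K^{-1}(s)$ is heavy in the integral theory and is not heavy in the rational theory.
\item[(iii)] For some nondegenerate $H$, the complexes $CF^{\inte}(H)$ and $CF^{\rat}(H)$ are not filtered chain homotopy equivalent. Their $\Z/2$-graded collections of finite bar lengths are different.
\end{enumerate}
\end{thm}

The coefficient field is $\Q$ on both sides. The proof first shows that the spectral invariants of functions of $K$ are determined, up to bounded error, by the valuations of the eigenvalues of the Seidel operator of the circle action. In the rational theory of a toric manifold these eigenvalues come from the critical points of a potential. We choose $M$ so that double covers of spheres of Chern number $-1$ contribute coefficients $\frac14$ to the potential, and so that these enter a cancellation
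\begin{equation}\label{cancel}
(1+\delta/4)^4(1-\delta)=1+O(\delta^2).
\end{equation}
The cancellation produces a gap in the set of valuations. In the integral theory we do not compute the contributions of the double covers. A symmetry of $M$ shows that their sum is even, while the term to be cancelled is odd. So the gap is not there. The sensitivity of a critical point to a small term in the potential is familiar from the work of Fukaya--Oh--Ohta--Ono on bulk deformations \cite{FOOO1}.

\begin{rem}
About the integral theory we use only the properties (F1)--(F4) and (S1)--(S3) below, and the fact that its counts are integers. Hence Theorem~\ref{main} applies to every Floer theory over $\Z$ with these properties, and the discrepancy cannot be removed by another natural perturbation scheme. We have not tried to minimize the dimension.
\end{rem}

Section 2 lists the properties of the two theories and computes the spectral invariants of functions of a moment map. Section 3 constructs $M$ and studies its Seidel operators. Theorem~\ref{main} is proved in \S4.

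\section{Floer theories and Hamiltonian circle actions}

\subsection{Properties of the Floer complexes}

Both theories have the following properties.

\smallskip
\noindent\textbf{(F1)} For nondegenerate $H$, the complex $CF(H)$ has an orthogonal basis over $\Lambda$ given by the contractible orbits with chosen cappings. The differential strictly lowers the action.

\smallskip
\noindent\textbf{(F2)} For $H\ge H'$ there is a continuation quasi-isomorphism $CF(H)\to CF(H')$ that does not raise the action. These maps are well defined, and compatible with composition, up to homotopies that do not raise the action. The action-preserving part of the map sends a capped orbit $x$ to $\pm x$ if $H-H'$ vanishes to infinite order along $x$. It sends $x$ to $0$ if $H-H'$ is not identically zero along $x$.

\smallskip
\noindent\textbf{(F3)} Continuation identifies all the homology groups with one space $HF$. For $0\ne a\in HF$, the infimum $c(a,H)$ of the actions of the cycles representing $a$ is finite, and
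\[
\min(H-H')\le c(a,H)-c(a,H')\le\max(H-H').
\]
So $c$ extends to all continuous $H$. For Poisson commuting autonomous Hamiltonians,
\[
c(a,H+H')\le c(a,H)+c(\mathbf 1,H').
\]

\noindent\textbf{(F4)} Let $K$ generate a circle action $\phi^t$, and put $(K\#H)_t=K+H_t\circ\phi^{-t}$. Up to a shift of the filtration, $CF(K\#H)$ is filtered homotopy equivalent to $CF(H)$. If $\max K=0$, these equivalences induce an automorphism $\sigma$ of $HF$, the \emph{Seidel operator}, with
\[
c(a,K\#H)=c(\sigma a,H).
\]

For the rational theory see \cite{Oh,FOOO2}. For the integral theory, the complexes, continuation maps, product and unit are those of \cite[Theorems A--C]{BX3}, and the filtered statements are treated in \cite[\S1.3]{BX3}. All bounds on the action hold for the same reason in both theories: a moduli space of negative energy is empty, and an empty moduli space contributes nothing. For the last part of (F2), take a fixed almost complex structure and the linear homotopy from $H$ to $H'$. A solution that preserves the action is a constant cylinder along which $H=H'$. If $H-H'$ vanishes to infinite order there, this cylinder is regular and has no automorphisms, so it counts $\pm1$. Property (F4) is Seidel's change of variables $u(s,t)\mapsto\phi^{-t}u(s,t)$ \cite{Se}, which transports all the data. Cappings are transported so that constant caps at the maximum of $K$ are preserved.

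\subsection{Functions of a moment map}

Fix one of the theories and a circle action with $\max K=0$. Let $\Sigma\subset\R$ be the set of numbers $-\mathrm{val}_T(\lambda)$, where $\lambda$ runs over the eigenvalues of $\sigma$ in an algebraic closure of $\Lambda$. Since $\Lambda$ is complete, the characteristic polynomial of $\sigma$ factors according to the valuations of its roots. This gives a $\sigma$-invariant decomposition $HF=\bigoplus_{s\in\Sigma}V_s$.

\begin{prop}\label{levels}
Let $h:\R\to\R$ be smooth. As $k\to+\infty$,
\begin{gather}
c(a,k\,h\circ K)\le k\,h(s)+O(1)\qquad\text{for }0\neq a\in V_s,\label{upper}\\
c(\mathbf 1,k\,h\circ K)=k\max_{s\in\Sigma}h(s)+O(1).\label{unit}
\end{gather}
Moreover $\Sigma\subset K(M)$.
\end{prop}

\begin{proof}
Fix $0\ne a\in V_s$.

\smallskip
\noindent\emph{Step 1.} After a finite extension of $\Lambda$, the operator $T^s\sigma$ on $V_s$ has eigenvalues of valuation zero. By the Cayley--Hamilton theorem its positive and negative powers are bounded. Hence $c(a,jK)=c(\sigma^ja,0)=js+O(1)$ for $j\in\Z$. By (F3) this gives $s\in K(M)$. Put $L=K-s$. Then there is $C$ such that
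\[
c(a,jL)\le C\qquad\text{for all }j\in\Z.
\]
We shall deduce that $c(a,k|L|)$ is bounded above independently of $k\ge1$.

\smallskip
\noindent\emph{Step 2.} For each $j$ choose a nondegenerate $H_j$ with $jL\le H_j\le jL+1$, and a cycle $\alpha_j\in CF(H_j)$ of action less than $C+2$ that represents $a$. Choose a nondegenerate $G$ with
\[
\min(0,L)-1\le G\le\min(0,L).
\]
Since $CF(G)$ has finite dimension, there is $b\ge0$ such that every boundary in it has a primitive whose action is larger by at most $b$. By (F4) the same $b$ works for all the Hamiltonians $G_j=(jL)\#G$. Put $\lambda=C+2+b$.

We have $G_j\le H_j$ and $G_j\le H_{j+1}$. The images of $\alpha_j$ and $\alpha_{j+1}$ in $CF(G_j)$ both represent $a$, so they are homologous in $CF^{<\lambda}(G_j)$. Also $G_j\ge-k|L|-1$ for $-k\le j<k$. By (F2),
\begin{equation}\label{agree}
\text{$\alpha_k$ and $\alpha_{-k}$ have the same image in $H_*(CF^{<\lambda}(H))$}
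\end{equation}
for every nondegenerate $H\le-k|L|-1$.

\smallskip
\noindent\emph{Step 3.} This step is Varolgunes' Mayer--Vietoris argument \cite{V}. Choose a smooth $\chi:\R\to\R$ with $kr-4\le\chi(r)\le kr-2$, constant on some interval $[-\delta,\delta]$ and strictly increasing elsewhere. Put
\[
f=\chi(L)+P,\qquad g=\chi(-L)+P,\qquad H^\pm=\chi(\pm|L|)+P .
\]
Here $P$ is a small time-dependent perturbation with $|P|<1$. We choose it so that all four Hamiltonians are nondegenerate and none of their orbits meets both $\{L>\delta\}$ and $\{L<-\delta\}$. Note that $H^+=\max(f,g)$ and $H^-=\min(f,g)$.

The continuation maps form a square that commutes up to filtered homotopy. Their action-preserving parts give a complex
\begin{equation}\label{gr}
0\to\mathrm{gr}\,CF(H^+)\to\mathrm{gr}\,CF(f)\oplus\mathrm{gr}\,CF(g)\to\mathrm{gr}\,CF(H^-)\to0 .
\end{equation}
By (F2) it splits into three parts. On orbits that meet $\{L>\delta\}$, the maps $H^+\to f$ and $g\to H^-$ are isomorphisms and the other two vanish. On orbits that meet $\{L<-\delta\}$ the roles of $f$ and $g$ are exchanged. On orbits contained in $\{|L|\le\delta\}$ all four maps are isomorphisms. So \eqref{gr} is exact.

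The actions form a discrete subset of $\R$ and the filtrations are complete. Therefore the part of action less than $\lambda$ in the total complex of the square is acyclic. We obtain an exact sequence
\[
H_*(CF^{<\lambda}(H^+))\to H_*(CF^{<\lambda}(f))\oplus H_*(CF^{<\lambda}(g))\to H_*(CF^{<\lambda}(H^-)).
\]
Now $f\le H_k$, $g\le H_{-k}$ and $H^-\le-k|L|-1$. By \eqref{agree}, the image of $(\alpha_k,\alpha_{-k})$ in the middle term comes from the left. So $c(a,H^+)\le\lambda$. Since $H^+\ge k|L|-5$, we conclude that
\begin{equation}\label{abs}
c(a,k|K-s|)\le\lambda+5\qquad\text{for all }k\ge1.
\end{equation}

\smallskip
\noindent\emph{Step 4.} For some integer $m\ge1$ we have $h\circ K\le h(s)+m|K-s|$. So \eqref{abs} implies \eqref{upper}. Decomposing $\mathbf 1$ along the spaces $V_s$ gives the upper bound in \eqref{unit}. For the lower bound, apply (F3) and then \eqref{upper} for $-h$:
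\begin{align*}
c(a,0)&\le c(a,-k\,h\circ K)+c(\mathbf 1,k\,h\circ K)\\
&\le-k\,h(s)+c(\mathbf 1,k\,h\circ K)+O(1).\qedhere
\end{align*}
\end{proof}

\section{A toric manifold and its Seidel operators}

\subsection{Counts of sections}

Let $M$ be a smooth projective toric variety with cocharacter lattice $N$. We identify a ray $\rho$ of its fan with its primitive vector. Let $D_\rho$ be the corresponding divisor, and put $d_\rho=d\cdot D_\rho$ for $d\in H_2(M;\Z)$. Let $\Eff$ be the set of integral classes in the Mori cone.

Given a toric K\"ahler form, let $K_\rho$ be the moment map of the rotation about $D_\rho$ that has maximum $0$ along $D_\rho$. Let $\sigma_\rho$ be its Seidel operator. The action defines a toric fibration $E_\rho\to\PP^1$ with fibre $M$, and a point of $D_\rho$ defines a section class $\kappa_\rho$. The Mori cone of $E_\rho$ is generated by $\kappa_\rho$ and that of $M$ \cite{GI}. We let $\rho=0$ stand for the trivial action.

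In either theory, counting spheres of class $\kappa_\rho+d$ with constraints in the fibres over $0$ and $\infty$ gives maps
\[
n_\rho(d):H^i(M)\to H^{i+2-2c_1(d)}(M),\qquad n_0(d):H^i(M)\to H^{i-2c_1(d)}(M).
\]
Put $S_\rho=\sum_dn_\rho(d)Q^d$. The maps $n_\rho^{\inte}(d)$ are defined over $\Z$. The following properties hold in both theories.

\smallskip
\noindent\textbf{(S1)} The maps $n_\rho(d)$ do not depend on the almost complex structure or on the toric K\"ahler form. They are natural under symplectomorphisms.

\smallskip
\noindent\textbf{(S2)} Suppose that, for some tame almost complex structure on $E_\rho$, the stable maps satisfying given constraints are finitely many simple spheres, all transversely cut out. Then the corresponding entry of $n_\rho(d)$ is their signed number.

\smallskip
\noindent\textbf{(S3)} The PSS and SSP maps $\Phi,\Psi$ are isomorphisms, and
\[
\Psi\Phi=S_0,\qquad\Psi\sigma_\rho\Phi=S_\rho,\qquad\sigma_\rho\sigma_{\rho'}=\sigma_{\rho'}\sigma_\rho .
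\]
These identities hold over the Novikov ring of $H_2(M)/(\ker\omega\cap\ker c_1)$, and hence over $\Lambda$ with $Q^d=T^{\omega(d)}$.

\smallskip
In the rational theory the $n_\rho(d)$ are ordinary Gromov--Witten invariants, which agree with the algebraic ones \cite{LiT}. There $S_0=\mathrm{id}$ \cite{PSS,Lu}, and for the rest of (S3) see \cite{Se,FOOO2}. In the integral theory the $S_\rho$ are the Seidel maps of \cite{BPX}. Properties (S1) and (S2) follow from \cite[Theorem 1.1 and \S1.3]{BX1}. The factorization $S_\rho=\Psi\sigma_\rho\Phi$ is established in \cite[\S1.1]{BX3}, in the proof of the corollary on the Seidel representation, and $\Phi$ is invertible by \cite[Theorem F]{BX3}. In both theories the $\sigma_\rho$ commute because they are changes of variables by commuting loops with a common fixed point.

By (S2), $n_\rho(d)=0$ unless $d\in\Eff$, and $n_0(0)=\mathrm{id}$. So we may define
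\[
X_\rho=S_0^{-1}S_\rho=\Phi^{-1}\sigma_\rho\Phi .
\]
Apply (S3) to a K\"ahler class that is injective on $H_2(M;\Z)$. Together with (S1), this shows that \emph{the $X_\rho$ commute as formal series in $Q$}.

\subsection{The fan}

Let $N=\Z^{27}$ have the basis
\[
z_{\nu j}\quad(1\le\nu\le3,\ 1\le j\le8),\qquad x_1,\quad x_2,\quad w .
\]
Put $J_1=J_2=\{1,\dots,7\}$ and $J_3=\{1,\dots,6\}$, and let $J'_\nu$ be the complement of $J_\nu$ in $\{1,\dots,8\}$. Put $m_1=m_2=2$ and $m_3=1$, and let
\[
\mathcal C=\{w\}\cup\{z_{\nu j}:j\le m_\nu\}=\{w,z_{11},z_{12},z_{21},z_{22},z_{31}\}.
\]
The rays of our fan are the basis vectors and the twelve vectors
\begin{equation}\label{rays}
\begin{gathered}
y_\nu=\sum_{j=1}^8z_{\nu j},\qquad p_\nu=x_1+x_2-\sum_{j\in J_\nu}z_{\nu j},\qquad q_\nu=-\sum_{j\in J'_\nu}z_{\nu j},\\
x_0=-x_1-x_2,\qquad q_0=-w,\qquad e=\sum_{\rho\in\mathcal C}\rho .
\end{gathered}
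\end{equation}
The cones are specified by the following construction. Start with
\[
B=(\PP^7\times\PP^1)\times(\PP^7\times\PP^1)\times(\PP^6\times\PP^2)\times\PP^1 .
\]
The $\nu$-th bracket has rays $z_{\nu j}$, $p_\nu$, $q_\nu$, taken modulo $x_1,x_2$. The last factor has rays $w,q_0$. Blow up the point $\bigcap_jD_{z_{\nu j}}$ in each bracket, which adds the rays $y_\nu$. Over the result take the toric $\PP^2$-bundle $M'$ with fibre rays $x_0,x_1,x_2$ and with the lifts \eqref{rays} of the other rays. This bundle is pulled back from $B$. Finally let $M$ be the blow-up of $M'$ along $\bigcap_{\rho\in\mathcal C}D_\rho$, which adds the ray $e$.

Then $M$ is smooth and projective, of complex dimension $27$. None of the sets
\begin{equation}\label{nonfaces}
\{x_0,x_1,x_2\},\qquad\mathcal C,\qquad\{z_{\nu1},\dots,z_{\nu8}\},\qquad\{e\}\cup\{z_{\nu j}:j>m_\nu\}
\end{equation}
spans a cone. Exchanging $\nu=1$ and $\nu=2$ defines an involution $\iota$ of $M$.

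The seven divisors $D_{p_\nu},D_{q_\nu}$ are the pull-backs of the hyperplane classes of the factors of $B$. We call
\[
\deg d=(d_{p_1},d_{p_2},d_{p_3},d_{q_0},d_{q_1},d_{q_2},d_{q_3})
\]
the \emph{multidegree} of $d$. Its entries are nonnegative on $\Eff$.

\begin{lem}\label{fano}
If $0\ne d\in\Eff$ and $\deg d=0$, then $c_1(d)>0$.
\end{lem}

\begin{proof}
Such a class is a nonnegative combination of invariant curves contracted by $M\to B$. Put $A_\nu=-D_{y_\nu}$ and $A=A_1+A_2+A_3$. Modulo classes from $B$, the linear relations among the $D_\rho$ give
\[
c_1\equiv7A-5D_e+3D_{x_0}=5(A-D_e)+(2A+3D_{x_0}).
\]
The second summand is pulled back from a class on $M'$ that is ample relative to $B$. Each $A_\nu$ is globally generated relative to $B$. The centre of the last blow-up is cut out by sections of line bundles that, modulo classes from $B$, are trivial or equal to some $A_\nu$. Hence $A-D_e$ is globally generated relative to $B$. It is also positive on curves contracted by $M\to M'$. The lemma follows.
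\end{proof}

Define the \emph{weight} of a class by
\[
\wt(d)=d_{p_1}+d_{p_2}+2d_{p_3}+7(d_{q_0}+d_{q_1}+d_{q_2}+d_{q_3}).
\]
By Lemma~\ref{fano}, for a large integer $\varepsilon$ the class
\begin{equation}\label{omega}
[\omega]=c_1+\varepsilon\,\wt
\end{equation}
is positive on all invariant curves, and so it is ample. We fix such an $\varepsilon$ and an $\iota$-invariant toric K\"ahler form $\omega$ in this class.

Introduce seven variables $\mathbf t=(t_1,t_2,t_3,t'_0,\dots,t'_3)$ of weights $1,1,2,7,7,7,7$. Let $\mathfrak w$ be the ideal generated by the monomials of weight at least $3$. By \eqref{omega}, only finitely many effective classes have a given multidegree and $c_1$ below a given bound. So we may substitute $Q^d=\mathbf t^{\deg d}$. This gives commuting operators
\[
X^{\rat}_\rho(\mathbf t)\ \text{ over }\Q[[\mathbf t]],\qquad X^{\inte}_\rho(\mathbf t)\ \text{ over }\Z[[\mathbf t]].
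\]

\begin{lem}\label{compare}
The operators $X^{\inte}_\rho(\mathbf t)$ and $X^{\rat}_\rho(\mathbf t)$ are congruent modulo the ideal generated by the squares of the seven variables.
\end{lem}

\begin{proof}
Let $\rho$ be a ray or $0$, and let $d\in\Eff$ have multidegree in $\{0,1\}^7$. It suffices to show that $n^{\inte}_\rho(d)=n^{\rat}_\rho(d)$.

Take a generic almost complex structure $J$ on $E_\rho$ close to the toric one. By Gromov compactness, each component of a $J$-holomorphic stable map of class $\kappa_\rho+d$ is constant or covers a simple sphere with class in $\Z_{\ge0}\kappa_\rho+\Eff$. Suppose that a simple sphere occurs with total multiplicity at least $2$. Then its class lies in $\Eff$ and has multidegree zero. By Lemma~\ref{fano} its Chern number is positive.

So passing from a non-simple stable map to the underlying simple one strictly lowers the Chern number. The usual dimension count \cite[Chapter 6]{MS} now shows that, in virtual dimension zero, the constrained moduli space consists of finitely many transversely cut out simple spheres. Apply (S2).
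\end{proof}

\subsection{Relations in the rational theory}

By McDuff--Tolman \cite{MT}, $X_\rho^{\rat}$ is quantum multiplication by an element of the form $D_\rho+O(Q)$, and
\begin{equation}\label{binomial}
\prod_{d_\rho>0}X_\rho^{d_\rho}=Q^d\prod_{d_\rho<0}X_\rho^{-d_\rho}\qquad(d\in\Eff).
\end{equation}
The additive relations come from the toric mirror theorem. Write $k\in N$ uniquely as $\sum k_\rho\rho$, with $k_\rho\ge0$ supported on a cone. Put $|k|=\sum k_\rho$ and $X^k=\prod X_\rho^{k_\rho}$. Let $u_\rho$ be the equivariant class of $D_\rho$, and for $j\in\Z$ put
\[
\Gamma_j(u)=\frac{\prod_{c\le0}(u+c\hbar)}{\prod_{c\le j}(u+c\hbar)} .
\]

\begin{thm}[Iritani {\cite[\S3]{Ir}}]\label{mirror}
There is an invertible formal change of variables $\tau=\tau(\eta)$, with coefficients in $\C[[\Eff]]$, between the parameter $\tau$ of big equivariant quantum cohomology and variables $(\eta_k)_{k\in N}$. It is centred at the point where $\eta_\rho=1$ for all rays and all other $\eta_k$ vanish. It is homogeneous for $\deg\eta_k=2-2|k|$ and $\deg Q^d=2c_1(d)$, and it has the following properties.
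\begin{enumerate}
\item[(a)] In the non-equivariant limit, the Seidel elements at $\tau(\eta)$ satisfy $\sum_k\eta_k\,k\otimes X^k=0$.
\item[(b)] Suppose that all $\eta_\rho=1$, and let $k$ run over the other elements of $N$. Then
\[
I=\sum_{d\in\Eff}\ \sum_{(\ell_k)\ge0}Q^d\prod_k\frac{\eta_k^{\ell_k}}{\ell_k!\,\hbar^{\ell_k}}\prod_\rho\Gamma_{d_\rho-\sum_k\ell_kk_\rho}(u_\rho)
\]
equals $\mathcal M(\tau(\eta))\Upsilon$. Here the coefficients of $\Upsilon$ are polynomial in $\hbar$, and the fundamental solution satisfies $\mathcal M(\tau)=\mathrm{id}+O(\hbar^{-1})$ and $\mathcal M(\tau)1=1+\tau/\hbar+O(\hbar^{-2})$.
\end{enumerate}
\end{thm}

For $\nu=1,2$ put $v_\nu=z_{\nu8}+x_1+x_2\in N$. These three rays span a cone.

\begin{prop}\label{linear}
The operators $X_\rho=X_\rho^{\rat}(\mathbf t)$ satisfy
\begin{equation}\label{lin}
\sum_\rho\rho\otimes X_\rho+\sum_{\nu=1}^2\frac{t_\nu^2}{4}\,v_\nu\otimes X^{v_\nu}+\sum_{k\in N}\theta_k\,k\otimes X^k=0,
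\end{equation}
where $\theta_k\in\mathfrak w\,\C[[\mathbf t]]$ and the last sum converges $\mathbf t$-adically.
\end{prop}

\begin{proof}
For $\nu=1,2$ let $\beta_\nu\in\Eff$ be the class of the relation $p_\nu+y_\nu-z_{\nu8}-x_1-x_2=0$. It has weight $1$ and Chern number $-1$. Let $\eta^\circ$ be the point with
\[
\eta_\rho=1,\qquad\eta_{v_\nu}=\tfrac14Q^{2\beta_\nu},
\]
and all other coordinates zero. We shall show that $I(\eta^\circ)=1+O(\hbar^{-2})$ modulo terms of weight at least $3$.

Put $\varphi(j)=j$ for $j\ge0$ and $\varphi(j)=j+1$ for $j<0$. Then $\Gamma_j(u)=O(\hbar^{-\varphi(j)})$, and $\Gamma_j(u)$ is divisible by $u$ if $j<0$. So a term of $I$ vanishes unless the rays with negative index span a cone.

\smallskip
\noindent\emph{Step 1.} Consider a nonzero term with all $\ell_k=0$ and $\wt(d)\le2$. All $d_{q_\nu}$ vanish. Put
\[
n_\nu=d_{p_\nu},\quad n=n_1+n_2+n_3\le2,\quad f=d_{x_0},\quad l=d_w,\quad a_\nu=n_\nu-d_{y_\nu}.
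\]
The identity $\sum d_\rho\rho=0$ gives $d_{x_1}=d_{x_2}=f-n$ and $d_e=-l$, and
\[
d_{z_{\nu j}}=\begin{cases}a_\nu+l&\text{for }j\le m_\nu,\\ a_\nu&\text{for the other five }j\in J_\nu,\\ a_\nu-n_\nu&\text{for }j\in J_\nu'.\end{cases}
\]
By \eqref{nonfaces} we have $f\ge0$ and all $a_\nu\ge0$, and if $l<0$ then some $a_\nu\ge-l$. The term is $O(\hbar^{-r})$ with $r=\psi_0+\psi_1+\psi_2+\psi_3+\chi$, where
\begin{align*}
\psi_0&=f+2\varphi(f-n),\\
\psi_\nu&=n_\nu+\varphi(n_\nu-a_\nu)+|J'_\nu|\,\varphi(a_\nu-n_\nu),\\
\chi&=\varphi(l)+\varphi(-l)+\sum_\nu\bigl(5a_\nu+m_\nu\varphi(a_\nu+l)\bigr).
\end{align*}

If $f\ge1$ then $\psi_0\ge1$. If $f=0$ then $\psi_0=0$ for $n\le1$, and $\psi_0=-2$ for $n=2$. If $a_\nu\ge1$ then $\varphi(a_\nu-n_\nu)\ge0$, so $\psi_\nu\ge0$. If $a_\nu=0$ then $\psi_\nu=0,2,3$ for $n_\nu=0,1,2$ respectively; note that $n_3\le1$.

Suppose that $(a_1,a_2,a_3,l)\ne0$. If $l\ge0$, then $\chi\ge5$. If $l=-j<0$, then $\chi\ge1+5j-4(j-1)\ge5$. In both cases $r\ge3$.

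Suppose instead that $(a_1,a_2,a_3,l)=0$. For $n=0$ we have $r=3f$. For $n=1$, and for $n_1=n_2=1$, we have $r\ge2$. For $n_\nu=2$ we have $r=1$ if $f=0$, and $r\ge4$ otherwise.

So modulo $O(\hbar^{-2})$ only $d=0$ and $d=2\beta_\nu$ remain. Put $U_\nu=u_{z_{\nu8}}u_{x_1}u_{x_2}$. The coefficient of $Q^{2\beta_\nu}$ is
\[
\frac{(-\hbar)^3U_\nu}{(2\hbar^2)^2}+O(\hbar^{-2})=-\frac{U_\nu}{4\hbar}+O(\hbar^{-2}).
\]

\smallskip
\noindent\emph{Step 2.} In the other terms of weight at most $2$, exactly one $\ell_{v_\nu}$ equals $1$, and $\wt(d)=0$. Compared with Step 1, the indices of $z_{\nu8},x_1,x_2$ drop by one, and there is an extra factor $\eta_{v_\nu}/\hbar$. The restrictions on $f,a_\nu,l$ still hold. Now $\psi_0$ is replaced by $f+2\varphi(f-1)\ge f$. The remaining part of $r$ is $0$ if $(a_1,a_2,a_3,l)=0$, and at least $4$ otherwise. So the term is $O(\hbar^{-2})$ unless $d=0$. For $d=0$ it equals $Q^{2\beta_\nu}U_\nu/(4\hbar)$, which cancels the term found in Step 1.

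\smallskip
\noindent\emph{Step 3.} Work modulo weight at least $3$. By Theorem~\ref{mirror}(b), $\Upsilon=\mathcal M^{-1}I=1+O(\hbar^{-1})$. So $\Upsilon=1$, and then $\tau(\eta^\circ)=0$. Hence the solution $\eta^*$ of $\tau(\eta^*)=0$ is congruent to $\eta^\circ$. By homogeneity, $\eta_k^*$ involves only classes with $c_1(d)=1-|k|$. So only finitely many pairs $(k,d)$ occur in each multidegree. Now substitute $Q^d=\mathbf t^{\deg d}$ in Theorem~\ref{mirror}(a) at $\eta^*$.
\end{proof}

\section{Proof of Theorem 1.1}

Specialize to one variable by putting
\[
t_1=t_2=t,\qquad t_3=t^2,\qquad t'_\nu=t^7 ,
\]
and write $X_\rho(t)$ for the resulting operators. Let $v$ be the $t$-adic valuation, extended to algebraic closures, with $v(t)=1$. Theorem~\ref{main} will follow from Proposition~\ref{levels} and the next two theorems.

In both proofs we denote the variable, or the eigenvalue, corresponding to $X_\rho$ by the same letter as the ray $\rho$. We abbreviate
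\[
\xi=x_1x_2,\quad\Pi_\nu=\prod_{j\in J_\nu}z_{\nu j},\quad Z=z_{11}z_{12}z_{21}z_{22}z_{31},\quad s_\nu=p_\nu-y_\nu .
\]
The relations \eqref{rays} form a basis of $H_2(M;\Z)$. The corresponding cases of \eqref{binomial} are
\begin{equation}\label{mult}
\begin{gathered}
y_\nu=\prod_{j=1}^8z_{\nu j},\qquad p_\nu\Pi_\nu=t_\nu\xi,\qquad q_\nu\prod_{j\in J'_\nu}z_{\nu j}=t'_\nu,\\
x_0\xi=1,\qquad q_0w=t'_0,\qquad e=wZ .
\end{gathered}
\end{equation}

\begin{thm}\label{gap}
The operator $X_e^{\rat}(t)$ has no eigenvalue with valuation in $(0,2]$.
\end{thm}

\begin{proof}
Suppose that it has one. Since the operators commute, there is a common eigenvector whose eigenvalues satisfy $0<v(e)\le2$. All the eigenvalues have valuation at least $0$, and they satisfy \eqref{lin} and \eqref{mult}. We write $\equiv$ for congruence modulo elements of valuation at least $3$.

\smallskip
\noindent\emph{Step 1.} From $e=wZ$ we get $v(w)\le v(e)\le2$. Hence $v(q_0)=7-v(w)\ge v(w)+3$. The only rays with nonzero $w$-coordinate are $w$, $e$ and $q_0$. So every monomial in the $w$-component of \eqref{lin} has valuation at least $v(w)$. Dividing this component by $w$, we obtain
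\begin{equation}\label{Z}
Z\equiv-1 .
\end{equation}
In particular each $z_{\nu1}$ is a unit. For $j\in J_\nu$, the $z_{\nu j}$-component of \eqref{lin} says that
\[
z_{\nu j}\equiv s_\nu-e\quad(j\le m_\nu),\qquad z_{\nu j}\equiv s_\nu\quad(j>m_\nu).
\]
So $s_\nu$ and $\Pi_\nu\equiv s_\nu^5(s_\nu-e)^{m_\nu}$ are units. By \eqref{mult}, $v(p_\nu)>0$. Hence $y_\nu$ and all $z_{\nu j}$ are units, and $q_\nu\equiv0$.

\smallskip
\noindent\emph{Step 2.} For $\nu=1,2$ the $z_{\nu8}$-component of \eqref{lin} is $z_{\nu8}(1+\Pi_\nu+t_\nu^2\xi/4)\equiv0$. Therefore
\begin{equation}\label{s12}
s_\nu^5(s_\nu-e)^2\equiv-(1+t_\nu^2\xi/4)\qquad(\nu=1,2).
\end{equation}
For $\nu=3$ we get $z_{37}\equiv z_{38}\equiv-y_3$. So $y_3\equiv y_3^2\Pi_3$, that is, $1\equiv(p_3-s_3)\Pi_3=t_3\xi-s_3\Pi_3$. Therefore
\begin{equation}\label{s3}
s_3^6(s_3-e)\equiv-(1-t_3\xi).
\end{equation}
Put $r_\nu=1-e/s_\nu$. Then $(s_\nu-e)^7$ is $r_\nu^{7-m_\nu}$ times the left side of \eqref{s12} or \eqref{s3}. It follows that
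\begin{equation}\label{Z7}
Z^7\equiv-r_1^{10}r_2^{10}r_3^6\,(1+t_1^2\xi/4)^2(1+t_2^2\xi/4)^2(1-t_3\xi).
\end{equation}

\smallskip
\noindent\emph{Step 3.} Apply \eqref{cancel} with $\delta=t^2\xi$. Then \eqref{Z} and \eqref{Z7} give
\[
1\equiv r_1^{10}r_2^{10}r_3^6=1-e\Bigl(\frac{10}{s_1}+\frac{10}{s_2}+\frac6{s_3}\Bigr)+O(e^2).
\]
By \eqref{s12} and \eqref{s3}, the residues of the $s_\nu$ are seventh roots of $-1$. So the bracket has nonzero residue, since otherwise $3/5$ would be an algebraic integer. Hence $v(e)\ge3$, a contradiction.
\end{proof}

\begin{thm}\label{nogap}
The operator $X_e^{\inte}(t)$ has an eigenvalue with valuation in $(0,2]$, and an eigenvalue with valuation $0$.
\end{thm}

\begin{proof}
We return to seven variables and work over $R=\Z_2[[\mathbf t]]$, where $\Z_2$ denotes the $2$-adic integers.

\smallskip
\noindent\emph{Step 1.} The operators $X_\rho^{\inte}(\mathbf t)$ act on the free module $V=H^*(M;\Z)\otimes R$. They generate a finite commutative $R$-algebra. Since $R$ is complete and local, this algebra is a product of local rings, and $V$ splits accordingly. Consider the point
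\begin{equation}\label{point}
z_{\nu j}=-1,\qquad y_\nu=x_i=1,\qquad w=e=p_\nu=q_\nu=q_0=0 .
\end{equation}
Let $W$ be the summand of $V$ supported at this point modulo $(2,\mathbf t)$. It is a free $R$-module. Let $F(\lambda)\in R[\lambda]$ be the characteristic polynomial of $X_e^{\inte}$ on $W$. The involution $\iota$ fixes the ray $e$ and the point \eqref{point}. So by (S1),
\begin{equation}\label{sym}
\text{$F$ is invariant under $t_1\leftrightarrow t_2$, $t'_1\leftrightarrow t'_2$.}
\end{equation}

\smallskip
\noindent\emph{Step 2.} Let $\bar R=R/(t_1^2,t_2^2,\mathfrak w)$. This is the free $\Z_2$-module with basis $1,t_1,t_2,t_1t_2,t_3$. Over $\bar R$ the integral operators equal the rational ones, by Lemma~\ref{compare}. By Proposition~\ref{linear}, $V\otimes\bar R$ is therefore a module over the algebra
\[
\mathcal A=\bar R[X_\rho]\Big/\Bigl(\textstyle\sum_\rho\rho\otimes X_\rho=0,\ \text{the relations \eqref{binomial}}\Bigr).
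\]
We claim that it is free of rank one.

By Lemma~\ref{fano}, modulo $\mathbf t$ the operator $X_\rho$ is $D_\rho\cup{}$ plus terms of lower degree. The $D_\rho$ generate $H^*(M;\Z)$. So $1$ generates the module, by induction on the degree and Nakayama's lemma.

Conversely, consider a minimal set of rays that does not span a cone. Its primitive relation is an effective class \cite{Ba}. By \eqref{binomial} and Lemma~\ref{fano}, the product of the corresponding variables is, modulo $\mathbf t$, either zero or a monomial of lower degree. Hence the graded ring associated with the degree filtration of $\mathcal A/(\mathbf t)$ is a quotient of the Stanley--Reisner presentation of $H^*(M;\Z_2)$. So $\mathcal A$ is generated over $\bar R$ by $\operatorname{rank}V$ elements. The surjection $\mathcal A\to V\otimes\bar R$ is then an isomorphism.

In particular $W\otimes\bar R$ is the completion $\widehat{\mathcal A}$ of $\mathcal A$ at the reduction of the point \eqref{point} modulo $(2,\mathbf t)$.

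\smallskip
\noindent\emph{Step 3.} We compute $\widehat{\mathcal A}$. In it $z_{\nu j},x_1,x_2$ are invertible. So \eqref{mult} eliminates $y_\nu,p_\nu,q_\nu,x_0,e$, and leaves the relation $q_0w=t'_0=0$. The other relations \eqref{binomial} give nothing new. Indeed, they already hold in the domain
\[
\Z[\mathbf t][z_{\nu j}^{\pm1},x_1^{\pm1},x_2^{\pm1},w,q_0]/(q_0w-t'_0),
\]
because they hold in its field of fractions. We use $e=wZ$ as a coordinate in place of $w$.

At \eqref{point} and modulo $\mathbf t$, the $z$- and $x$-components of the linear relation hold. Their Jacobian matrix with respect to $z_{\nu j},x_1,x_2$ is block diagonal. It has three blocks of determinant $-7$ and one block of determinant $3$. These numbers are odd. So the formal implicit function theorem expresses $z_{\nu j},x_1,x_2$ as power series in $e$ over $\bar R$, with $\xi=1$ modulo $\mathbf t$. The $w$-component gives $q_0=w(1+Z)$. Thus
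\[
\widehat{\mathcal A}=\bar R[[e]]/(e^2g),\qquad g=1+Z .
\]

The computations that led to \eqref{s12}--\eqref{Z7} are exact over $\bar R$, where $t_1^2=t_2^2=0$ and $t_3\xi=t_3$. They give
\begin{gather*}
s_1^5(s_1-e)^2=s_2^5(s_2-e)^2=-1,\qquad s_3^6(s_3-e)=-1+t_3,\\
Z^7=-r_1^{10}r_2^{10}r_3^6(1-t_3).
\end{gather*}
By the uniqueness in Hensel's lemma, the $s_\nu$ and $g$ have coefficients in the subring $R'=\Z_2[t_3]/(t_3^2)$. Since $s_\nu=Z=-1$ at $e=t_3=0$, we find
\[
g=\frac{t_3-26e}{7}+O(e^2,\,et_3).
\]
The algebra $\widehat{\mathcal A}$ is finite over $\bar R$, so $g$ is nonzero modulo $(2,t_3)$. By Weierstrass preparation over $R'$, $g$ is a unit times a distinguished polynomial $G\in R'[e]$. Hence
\begin{equation}\label{Fbar}
F(\lambda)=\lambda^2G(\lambda)\ \text{ over }\bar R,\qquad G(0)=u\,t_3\ \text{ with }u\in\Z_2^\times .
\end{equation}
At $\mathbf t=0$ we have $G=\lambda G_1$, where $G_1$ is monic and $G_1(0)$ is $26$ times a unit. So $G_1$ is not constant, and its roots are nonzero.

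\smallskip
\noindent\emph{Step 4.} By \eqref{sym} and \eqref{Fbar}, the coefficient of $\lambda^2$ in $F$ is
\[
u\,t_3+c\,(t_1^2+t_2^2)\pmod{\mathfrak w}
\]
for some $c\in\Z_2$. After the specialization to one variable it becomes $(u+2c)t^2+O(t^3)$. Since $u$ is odd, it has valuation exactly $2$.

The specialized polynomial $F$ divides the characteristic polynomial of $X_e^{\inte}(t)$. The valuations of the roots of the latter are given by its Newton polygon, so they may be computed over $\Q_2((t))$. By Step 3, exactly three roots of $F$ have positive valuation, and at least one has valuation $0$. Up to sign, the coefficient of $\lambda^2$ is a sum of products of all but two roots. Each product contains one of the three roots of positive valuation. So one of these three has valuation at most $2$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{main}]
Let $K=K_e$. By (S3), $\sigma_e$ is conjugate to $X_e$ at $Q^d=T^{\omega(d)}$. Conjugate further by the operator that multiplies $H^{2i}(M)$ by $T^i$. By \eqref{omega} the result is $T\,X_e(t)$ with $t=T^\varepsilon$. So in either theory
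\[
\Sigma=\{-1-\varepsilon\,v(\lambda):\lambda\text{ is an eigenvalue of }X_e(t)\}.
\]
By Theorems~\ref{gap} and~\ref{nogap}, $\Sigma^{\inte}$ contains $-1$ and a point $s\in[-1-2\varepsilon,-1)$ that is not in $\Sigma^{\rat}$. Choose a smooth $h:\R\to[0,1]$ with $h(s)=1$ that vanishes on $\Sigma^{\rat}\cup\{-1\}$.

\smallskip
\noindent\emph{Step 1.} By \eqref{unit}, in either theory
\[
\gamma(k\,h\circ K)=k\bigl(\max_\Sigma h-\min_\Sigma h\bigr)+O(1).
\]
This proves (i). Next, $\zeta^{\rat}(h\circ K)=0$, so $K^{-1}(s)$ is not heavy in the rational theory. Given any autonomous $H$ and any $\delta>0$, there is a smooth $h_1$ with $h_1\circ K\le H$ and $h_1(s)=\min_{K^{-1}(s)}H-\delta$. Then \eqref{unit} gives $\zeta^{\inte}(H)\ge h_1(s)$. This proves (ii).

\smallskip
\noindent\emph{Step 2.} In either theory $c(\cdot,H)$ is a non-archimedean norm on $HF$, written additively. Let $\mathcal D(H)$ be the induced norm of a fixed generator of the top exterior power of $HF$. For any basis $(a_i)$ we have
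\[
\mathcal D(H)\le\sum_ic(a_i,H)+m,
\]
where the integer $m$ depends only on the basis. Equality holds if the basis is orthogonal. Any two of these norms have a common orthogonal basis \cite{UZ}. In particular $\mathcal D$ is $C^0$-continuous, by (F3).

In the rational theory, take a basis adapted to the spaces $V_{s'}$. Then \eqref{upper} shows that $\mathcal D^{\rat}(k\,h\circ K)$ is bounded above. In the integral theory, take a common orthogonal basis for $c(\cdot,0)$ and $c(\cdot,k\,h\circ K)$. Since $h\ge0$, the second norm dominates the first. Hence
\[
\mathcal D^{\inte}(k\,h\circ K)-\mathcal D^{\inte}(0)\ge c^{\inte}(\mathbf 1,k\,h\circ K)-c^{\inte}(\mathbf 1,0)=k+O(1).
\]
So $\mathcal D^{\inte}-\mathcal D^{\rat}$ is continuous and unbounded along the ray through $h\circ K$. Nondegenerate Hamiltonians are dense. Therefore there is a nondegenerate $H$ with
\begin{equation}\label{D}
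\mathcal D^{\inte}(H)\not\equiv\mathcal D^{\rat}(H)\pmod\Z .
\end{equation}
A filtered homotopy equivalence induces an isometry on homology, and so it preserves $\mathcal D$ modulo $\Z$. Hence there is none between $CF^{\inte}(H)$ and $CF^{\rat}(H)$.

\smallskip
\noindent\emph{Step 3.} By \cite{UZ}, each complex has a graded orthogonal basis consisting of cycles that give an orthogonal basis of $HF$, and of one pair $(y,\partial y)$ for each finite bar. The alternating sum of the actions of a graded orthogonal basis is independent of the basis modulo $\Z$. By (F1) it is the same for the two complexes. Since $M$ has no odd cohomology, this sum equals, up to an overall sign and modulo $\Z$, the number $\mathcal D(H)$ plus the sum of the finite bar lengths with signs given by their parities. By \eqref{D}, these signed sums of bar lengths differ. This proves (iii).
\end{proof}

\end{document}
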